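\documentclass[11pt,twoside]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[left=2.5cm,right=2.5cm,top=2.5cm,bottom=3cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand*{\QEDB}{\hfill\ensuremath{\square}\par\medskip}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
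\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\ext}{\mathord{\textstyle\bigwedge}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\pr}{pr}

\begin{document}

\title[Betti numbers of abelian surfaces]{Betti numbers of abelian surfaces and smoothings of translation scrolls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this article, we estimate the graded Betti numbers of abelian surfaces with a polarization of type $(1,d)$. For a general surface we determine the whole weight two row of the Betti table up to a polynomial factor, and so obtain the exact exponential growth rate of each of its entries. More precisely, for all $p\leq d/2-3$ we show that $b_{p,2}\geq\frac{d}{p+2}\binom{2p+4}{d-p-2}$ whenever the polarization is base point free. On a general surface this bound is sharp up to a factor which is $O(p)$ as long as $p/d$ stays away from $1/2$. The proof counts the syzygies of a translation scroll that come from rank two bundles and shows that all of them survive in a smoothing. One consequence is that the conjecture of Gross and Popescu on property $N_p$ is true only for $d=10,11,13$. In contrast, the resolution becomes natural after a general twist by $\Pic^0$, and then we compute all Betti numbers exactly.
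\end{abstract}

\maketitle

\section{Introduction}

Let $L$ be a line bundle of type $(1,d)$ on an abelian surface $A$, where $d\geq 5$, and let $V=H^0(L)$. For a line bundle $\alpha$ on $A$, the Koszul group $K_{p,q}(A,\alpha;L)$ is the cohomology of
$$\ext^{p+1}V\otimes H^0(\alpha\otimes L^{q-1})\to\ext^{p}V\otimes H^0(\alpha\otimes L^{q})\to\ext^{p-1}V\otimes H^0(\alpha\otimes L^{q+1}).$$
We omit $\alpha$ when it is trivial. The dimensions $b_{p,q}$ of the groups $K_{p,q}(A,L)$ are the graded Betti numbers of the section ring of $L$, and $L$ has property $N_p$ if $b_{i,q}=0$ for $i\leq p$ and $q\geq 2$. In this article we ask how large these numbers are when $(A,L)$ is general.

For a general K3 surface the answer comes from the generic Green conjecture. The resolution is \emph{natural}, meaning that $b_{p+1,1}$ and $b_{p,2}$ are never both non-zero, so the Hilbert function determines it (see \cite{V2}, and \cite{AFPRW}, \cite{RS}, \cite{P} for approaches through tangent developables and K3 carpets). For abelian surfaces, resolutions were worked out for $d=5$ in \cite{Ma} and for $d=7$ in \cite{MS}. Gross and Popescu proved in \cite{GP} that a general surface has $N_1$ for $d\geq 10$, and they conjectured that it then has $N_{\lfloor d/2\rfloor-4}$, as a natural resolution would. Sufficient conditions for $N_p$ that are quadratic in $p$ were given by K\"uronya and Lozovanu, Ito, and Rojas (see \cite{KL}, \cite{I}, \cite{R}). On the degenerate side, Park computed Betti tables of tangent developables of elliptic normal curves of degree at most $16$ (see \cite{P}, Section 4).

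The Hilbert function gives the size of $b_{p,2}$ up to a polynomial factor when $2p+6>d$ (see Remark \ref{easy}). Our main result treats all the remaining values of $p$. Put
$$\beta(d,p)=\frac{d}{p+2}\binom{2p+4}{d-p-2}.$$

\begin{theorem}\label{A}
(See Theorems \ref{upper} and \ref{lower}) Let $p\geq 0$ and $d\geq 2p+6$, and let $(A,L)$ be an abelian surface with a line bundle of type $(1,d)$.
\begin{itemize}
\item[$(1)$] If $L$ is base point free, then $b_{p,2}\geq\beta(d,p)$.
\item[$(2)$] If $(A,L)$ is general, then
$$\beta(d,p)\leq b_{p,2}\leq 2(p+1)\left(\frac{d-p-2}{d-2p-4}\right)^3\beta(d,p).$$
\end{itemize}
\end{theorem}

By Stirling's formula, this gives the growth rate on the whole interval where it cannot be read off from the Hilbert function.

\begin{corollary}\label{rate}
Let $d\to\infty$ and $p/d\to x$ with $1/3<x<1/2$. For general $(A,L)$ of type $(1,d)$ we have
$$\frac1d\log b_{p,2}\longrightarrow 2x\log(2x)-(1-x)\log(1-x)-(3x-1)\log(3x-1).$$
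\end{corollary}

So Betti numbers which the conjecture of Gross and Popescu predicts to vanish are exponentially large, unlike what happens for K3 surfaces. Note also that $\beta(d,p)=0$ exactly when $d\geq 3p+7$. Hence, for $d\geq 8$, a general surface has $N_p$ if and only if $d\geq 3p+7$, and the conjecture holds for $d=10,11,13$ and for no other $d\geq 10$. We do not obtain the exact value of $b_{p,2}$ when it is non-zero, and we do not claim that the factor in Theorem \ref{A} (2) is optimal.

The next result shows that all of this excess disappears after a general twist.

\begin{theorem}\label{B}
(See Theorem \ref{twisted}) Let $(A,L)$ be general of type $(1,d)$ and let $\alpha\in\Pic^0(A)$ be general. Put $\delta_p=d\left[\binom{d-3}{p}-\binom{d-3}{p-1}\right]$. Then $K_{p,q}(A,\alpha;L)=0$ for $q\neq 1,2$, and for all $p$
$$\dim K_{p,1}(A,\alpha;L)=\max(\delta_p,0),\qquad \dim K_{p-1,2}(A,\alpha;L)=\max(-\delta_p,0).$$
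\end{theorem}

We prove both theorems by degenerating $A$ to a translation scroll $X$ of an elliptic normal curve $E$, a degeneration used in \cite{GP}. In Section 2 we follow Voisin \cite{V2} and Ein--Lazarsfeld \cite{EL} in passing to a symmetric product of $E$. There the linear syzygies of $X$ are the sections of the kernel of a surjection of vector bundles. Section 3 contains the upper bound. It uses Koszul complexes of linear forms with no common zero on a Grassmannian of lines, an idea taken from the theory of Koszul modules (see \cite{AFPRW}, \cite{RS}).

Semicontinuity cannot give the lower bound, which we prove in Section 4. A Buchsbaum--Rim complex singles out a space of syzygies of $X$ whose dimension can be computed exactly. We show that this space is spanned by limits of the classes that Voisin \cite{V1} and Aprodu--Nagel \cite{AN} attach to rank two bundles, and that these bundles extend to a smoothing of $X$. For the curve $E$ itself, spanning by geometric syzygies was proved by von Bothmer and Hulek in \cite{BH}. The twisted case is treated in Section 5.

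\subsection*{Convention} The ground field is $\CC$. Binomial coefficients $\binom ab$ are zero unless $0\leq b\leq a$, and $\ext^k\cF(l)$ means $(\ext^k\cF)\otimes\cO(l)$. We use throughout the abbreviations
$$m=p+2,\qquad n=d-m,\qquad r=d-2m,\qquad j=3m-d=m-r.$$
Thus $\beta(d,p)=\frac dm\binom{2m}{j}$, and the hypothesis of Theorem \ref{A} reads $r\geq 2$, or equivalently $j\leq m-2$.

\section{Syzygies of abelian surfaces and translation scrolls}

The purpose of this section is to express the linear syzygies of a translation scroll through a vector bundle on $\PP^{m-1}$. We begin with the facts on abelian surfaces that make this sufficient.

\subsection{Abelian surfaces and their degenerations} Define
$$\chi(d,m)=d\left[\binom{d-3}{m-1}-\binom{d-3}{m-2}\right]-\binom dm .$$

\begin{lemma}\label{euler}
Let $L$ be a base point free line bundle of type $(1,d)$ on $A$ and let $M_L=\ker(V\otimes\cO_A\to L)$.
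\begin{itemize}
\item[$(1)$] For $2\leq m<d$ we have $b_{m-1,1}-b_{m-2,2}=\chi(d,m)$, and $b_{m-q,q}=0$ for $q\geq 3$.
\item[$(2)$] For non-trivial $\alpha\in\Pic^0(A)$ and $a,i\geq 0$ we have $K_{a-i,i+1}(A,\alpha;L)=H^i(\ext^aM_L\otimes L\otimes\alpha)$.
\end{itemize}
\end{lemma}

\noindent\textit{Proof.} The exact sequence
$$0\to\ext^aM_L\otimes L\to\ext^aV\otimes L\to\ext^{a-1}V\otimes L^2\to\dots\to L^{a+1}\to 0$$
is an acyclic resolution, and it remains one after tensoring by $\alpha$. Since $H^0(\alpha)=0$, this gives (2). For (1) take $a=m-1$. Then $h^0=\binom dm+b_{m-1,1}$ and $h^i=b_{m-1-i,i+1}$ for $i\geq1$. The group $H^2$ is dual to $H^0(\ext^{d-m}M_L)\subset\ext^{d-m-1}V\otimes H^0(M_L)=0$. Finally $h^0(L^i)=di^2$, so the Euler characteristic is the coefficient of $x^m$ in $dx(1-x)(1+x)^{d-3}$. \QEDB

\begin{remark}\label{easy}
If $r\leq 1$ and $m<d$, then $-\chi(d,m)\geq\frac12\binom dm$. Therefore $\frac12\binom{d}{p+2}\leq b_{p,2}\leq 4d\binom dp$, and the two sides differ by a polynomial factor.
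\end{remark}

Let $E=\CC/\Lambda$ be a general elliptic curve and let $\tau\in\CC$ be general; in particular $\tau$ is not torsion in $E$. For a section $f$ of a line bundle $B$ on $E$ we write $f^{\pm}(z)=f(z\pm\tau)$. These are sections of the translated bundles $B^{\pm}$. When we work on $E$, the letter $L$ stands for a line bundle of degree $d$ on $E$, and $V=H^0(E,L)$.

\begin{definition}
The translation scroll $X\subset\PP^{d-1}$ is the union of the lines joining $z$ to $z+\tau$, where $z$ runs over the elliptic normal curve $E\subset\PP^{d-1}$.
\end{definition}

Let $\pi:\widetilde X=\PP(L\oplus L^+)\to E$. The two summands give sections $u$ of $\cO(1)\otimes\pi^*L^{-1}$ and $v$ of $\cO(1)\otimes\pi^*(L^+)^{-1}$. The map $\nu:\widetilde X\to X$ is defined by the sections $fu+f^+v$ with $f\in V$. Divisors of degree four on $E$ impose independent conditions on $V$. It follows that $\nu$ is an immersion, that distinct lines meet only on $E$, and that the two branches along $E$ are transversal. Thus $X$ is the normal crossing surface obtained by gluing $\Sigma_0=\{v=0\}$ to $\Sigma_\infty=\{u=0\}$, the point of $\Sigma_0$ over $z$ being identified with the point of $\Sigma_\infty$ over $z-\tau$. In particular $H^0(\cO_X(1))=V$.

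We need the following known result (see \cite{GP}, Section 3, and also \cite{DHS}).

\begin{theorem}\label{smoothable}
For $d\geq 5$ and general $(E,\tau)$, the scroll $X$ is a flat limit in $\PP^{d-1}$ of abelian surfaces embedded by complete linear series of type $(1,d)$.
\end{theorem}

These abelian surfaces form an irreducible subset of the Hilbert scheme. So we can choose a flat family $\cX\subset\PP^{d-1}_T$ over a smooth pointed curve $(T,0)$ such that $\cX_0=X$ and the other fibres are abelian surfaces with the Betti numbers of a general one. We fix this family. Since $X$ is integral and Gorenstein, semicontinuity shows that $\omega_X$ is trivial. As $\chi(\cO_X)=0$, we get $h^1(\cO_X)=2$.

\subsection{A vector bundle on the symmetric product} From now until the end of Section 4 we assume $m\geq 2$ and $r\geq 2$. Let $E_k$ be the $k$-th symmetric product of $E$, with sum map $\sigma:E_k\to E$. Put $S=E_m$ and let $\cD\subset E\times S$ be the universal divisor. For a line bundle $B$ on $E$, let $B^{[m]}=\pr_{S*}(B\otimes\cO_{\cD})$, and let $B^{(m)}$ be the line bundle on $S$ to which $B^{\boxtimes m}$ descends. A section $f$ of $B$ gives a section $f^{(m)}$ of $B^{(m)}$. Set
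$$\cT=\cO^{[m]}/\cO_S,\qquad N=\det L^{[m]}=L^{(m)}\otimes\det\cT .$$
At a reduced divisor $D=y_1+\dots+y_m$, an element of $\cT$ is a tuple $(f_1,\dots,f_m)$ modulo constants. Let $\Gamma\subset S$ be the irreducible divisor where $y_2=y_1+\tau$ for some numbering. Let $\cF\subset\cT$ be the subsheaf of sections that satisfy $f_1=f_2$ at the general point of $\Gamma$. It is reflexive, because $\cT/\cF$ is a torsion free sheaf on $\Gamma$.

\begin{lemma}\label{voisin}
We have $K_{m-1,1}(X,\cO_X(1))=H^0(S,\cF\otimes N)$.
\end{lemma}

\noindent\textit{Proof.} Regard $\psi\in V\otimes\ext^{m-1}V$ as a section $\psi(y_1;y_2,\dots,y_m)$ of $L^{\boxtimes m}$ which is alternating in $y_2,\dots,y_m$. It is a Koszul cycle for $E$ if and only if it vanishes for $y_1=y_2$. The pullback of $N$ to $\cD=E\times E_{m-1}$ is $L\boxtimes\det L^{[m-1]}$ twisted by the ideal of the universal divisor. Hence the cycles for $E$ form the space $H^0(\cO^{[m]}\otimes N)$. At a reduced divisor the components of $\psi$ are
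\begin{equation}\label{components}
\psi_i=(-1)^{i-1}\psi(y_i;y_1,\dots,\widehat{y_i},\dots,y_m).
\end{equation}
The boundaries form the subspace $\ext^mV=H^0(N)$, and $\cO_S$ is a direct summand of $\cO^{[m]}$. So $K_{m-1,1}(E,L)=H^0(\cT\otimes N)$.

Now restrict the Koszul differential of $\psi$ to $\widetilde X$. The coefficients of $u^2$ and $v^2$ give the condition for $E$. The coefficient of $uv$ gives
$$\psi(z;z+\tau,y_3,\dots,y_m)+\psi(z+\tau;z,y_3,\dots,y_m)=0,$$
which says that $\psi_1=\psi_2$ along $\Gamma$. \QEDB

To describe $\cF$ we introduce two bundles on $S$. Let $D^+$ be the translate of $D$ by $-\tau$ and let $\cH=\pr_{S*}\cO(\cD+\cD^+)$. This bundle has rank $2m$, and its fibre at $D$ consists of the elliptic functions with poles bounded by $D+D^+$.

Let $\cA$ be the bundle whose fibre at $D$ consists of the meromorphic functions $\Phi$ on $\CC$, taken modulo constants, which have elliptic derivative and poles bounded by the preimage of $D$. It has rank $m+1$. If $\zeta$ is the Weierstrass zeta function, a local frame is given by $z$ and the divided differences of $y\mapsto\zeta(z-y)$ along $D$. The residue pairing identifies $\cT^\vee$ with $\pr_{S*}\cO(\cD)/\cO_S$. Taking the two periods of $\Phi$, we obtain
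\begin{equation}\label{periods}
0\to\cT^\vee\to\cA\to\cO_S^{\oplus 2}\to 0 .
\end{equation}
Finally define $\partial:\cA\to\cH$ by $\partial\Phi(z)=\Phi(z+\tau)-\Phi(z)$.

\begin{proposition}\label{kernel}
The sheaf $\cF$ is locally free of rank $m-1$, and there is an exact sequence
\begin{equation}\label{main}
0\to\cF\to\cH^\vee\xrightarrow{\ \partial^\vee\ }\cA^\vee\to 0 .
\end{equation}
The inclusion $\cF\subset\cT$ is given by restricting functionals to $\pr_{S*}\cO(\cD)\subset\cH$.
\end{proposition}

\noindent\textit{Proof.} If $\partial\Phi=0$, the poles of $\Phi$ form a finite subset of $E$ invariant under translation by $\tau$, so there are none. Then $\Phi$ is a multiple of $z$, and it is zero because $\partial z=\tau$. Thus $\partial$ is injective on every fibre and $\cF'=\ker\partial^\vee$ is a bundle of rank $m-1$. Its elements kill the constants, so restriction defines a map $\cF'\to\cT$.

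Outside $\Gamma$ the divisors $D$ and $D^+$ are disjoint, and every principal part along $D^+$ is that of some $\partial\Phi$. So $\cF'\to\cT$ is an isomorphism there. At a reduced divisor its inverse sends $(f_i)$ to the functional
$$w\mapsto\sum_i f_i\left(\Res_{y_i}w\,dz+\Res_{y_i-\tau}w\,dz\right).$$
Near a general point of $\Gamma$, put $\epsilon=y_2-\tau-y_1$. The bundle $\cH$ has a frame made of $\epsilon^{-1}(\zeta(z-y_1)-\zeta(z-y_2+\tau))$ and of sections whose residues are holomorphic in $D$. On the first of these the functional takes the value $(f_1-f_2)/\epsilon$. Hence $\cF'$ and $\cF$ agree in codimension one. Both are reflexive, so they are equal. \QEDB

Let $\PP=\sigma^{-1}(0)=|M|\cong\PP^{m-1}$, where $M$ has degree $m$. If $t\in H^0(M)$ defines $D$, a function in the fibre of $\cH$ at $D$ is a section of $M\otimes M^+$ divided by $tt^+$. Since $H^1(T_{\PP})=0$, the sequence \eqref{periods} splits on $\PP$. Therefore
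\begin{equation}\label{restrictions}
\cT|_{\PP}=\Omega_{\PP},\qquad\cH|_{\PP}=\cO(2)^{\oplus 2m},\qquad\cA|_{\PP}=T_{\PP}\oplus\cO^{\oplus 2},\qquad\det\cF|_{\PP}=\cO(-3m).
\end{equation}
Also $L^{(m)}|_{\PP}=\cO(d)$ and $N|_{\PP}=\cO(n)$. Note that $\cH$, $\cA$ and $\partial$ are equivariant for the translation action of $E$ on $S$.

\begin{lemma}\label{fibre}
In the situation above, the following hold.
\begin{itemize}
\item[$(1)$] Let $\cB\to\cB'$ be an equivariant map of equivariant bundles on $S$. Then the rank of $H^0(S,\cB\otimes N)\to H^0(S,\cB'\otimes N)$ is $d/m$ times the rank of $H^0(\PP,\cB(n))\to H^0(\PP,\cB'(n))$.
\item[$(2)$] $H^i(\PP,\cF(n))=0$ for $i\geq 2$, and $\frac dm\chi(\PP,\cF(n))=\chi(d,m)$.
\end{itemize}
\end{lemma}

\noindent\textit{Proof.} (1) The action map $E\times\PP\to S$ is the base change of multiplication by $m$ on $E$ along $\sigma$. It pulls $\cB$ back to the pullback of $\cB|_{\PP}$, and it pulls $N$ back to $\cL\boxtimes\cO(n)$ with $\deg\cL=md$. So the kernel and the image of $\sigma_*(\cB\otimes N)\to\sigma_*(\cB'\otimes N)$ become direct sums of copies of $\cL$ on an \'etale cover of degree $m^2$. They therefore have no $H^1$, and their degree is $d/m$ times their rank.

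(2) By \eqref{main} and \eqref{restrictions}, $\cF(n)$ is the kernel of a surjection $\cO(n-2)^{\oplus 2m}\to\Omega_{\PP}(n)\oplus\cO(n)^{\oplus 2}$, and neither term has higher cohomology. Its Euler characteristic is $2m\binom{d-3}{m-1}-m\binom{d-2}{m-1}-\binom{d-1}{m-1}=\frac md\chi(d,m)$. \QEDB

\section{Upper bounds for the Betti numbers}

In this section all sheaves are restricted to $\PP$. Our task is to bound $h^1(\cF(n))$.

Assume $m\geq3$ and put $U=H^0(M)$. By \eqref{periods} and \eqref{main} there is a surjection $\cH^\vee=F\otimes\cO(-2)\to\Omega_{\PP}$ with $\dim F=2m$. It is given by a map $F\to H^0(\Omega_{\PP}(2))=\ext^2U^\vee$, and surjectivity means that the resulting linear forms have no common zero on $\Gr(2,U)$. This Grassmannian has dimension $2m-4$. So a general subspace $F_0\subset F$ of dimension $2m-3$ has the same property. Let $\cF_0$ and $\cF_1$ be the kernels of the surjections from $F_0\otimes\cO(-2)$ and $F\otimes\cO(-2)$ onto $\Omega_{\PP}$. We have exact sequences
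\begin{equation}\label{two}
0\to\cF\to\cF_1\to\cO^{\oplus 2}\to 0,\qquad 0\to\cF_0\to\cF_1\to\cO(-2)^{\oplus 3}\to 0 .
\end{equation}
Define the integers $c_l$ by
$$\sum_l c_lx^l=\frac{(1-x^2)^{2m-3}}{(1-x)^{2m}},\qquad\text{so that}\qquad c_l=\sum_{i\geq 0}\binom{i+2}{2}\binom{2m}{l-2i}.$$

\begin{lemma}\label{bott}
For $l\leq m-2$ we have $\sum_{k\geq 0}\sum_{a\leq m-2}h^a(\ext^k\cF_0(l))\leq 2c_l$.
\end{lemma}

\noindent\textit{Proof.} Let $R=\Sym(U^\vee\oplus U^\vee)$ be the bigraded ring of polynomial functions of $(s,b)\in U\oplus U$. Elements of $F_0$ give alternating forms in $(s,b)$, of bidegree $(1,1)$. Let $K_\bullet=\ext^\bullet F_0\otimes R$ be their Koszul complex.

The bundle $\ext^k\cF_0(l)$ has a right resolution with $\ext^{k-i}F_0\otimes\Sym^i\Omega_{\PP}(l-2k+2i)$ in degree $i$. By the Euler sequence, $\Sym^i\Omega_{\PP}$ is in turn resolved by
$$\Sym^iU^\vee\otimes\cO(-i)\to\Sym^{i-1}U^\vee\otimes\cO(-i+1).$$
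These maps commute with multiplication by sections of $\Omega_{\PP}$, so we get a resolution of $\ext^k\cF_0(l)$ by sums of line bundles. Such sums have only $H^0$ and $H^{m-1}$. Hence the complex of global sections computes $H^a$ for $a\leq m-2$. Up to a shift, this complex is the cone of the derivation $\sum s_i\,\partial/\partial b_i$, which maps the part of $K_\bullet$ of bidegree $(l-k,k)$ to the part of bidegree $(l-k+1,k-1)$. Thus the sum in the statement is at most twice the dimension of the homology of $K_\bullet$ in total degree $l$.

By the Cauchy formula and the Borel--Weil theorem,
$$R=\bigoplus_{\ell\geq0}R_\ell\otimes\Sym^\ell\CC^2,\qquad R_\ell=\bigoplus_{i}H^0(\Gr(2,U),\Sym^\ell\mathcal U^\vee(i)),$$
where $\mathcal U$ is the tautological subbundle. The module $R_\ell$ starts in total degree $\ell$. By Bott's theorem (see \cite{W}, Chapter 4), $\Sym^\ell\mathcal U^\vee(i)$ has intermediate cohomology only if $i\leq 1-m$ and $\ell+i\geq-1$. So for $\ell\leq m-3$, $R_\ell$ is a maximal Cohen--Macaulay module over the coordinate ring of $\Gr(2,U)$, and a basis of $F_0$ is a regular sequence on it. For $\ell\geq m-2$, the module $R_\ell$ contributes in total degree $l\leq m-2$ only to $K_0$. It follows that $K_\bullet$ has no higher homology in total degree $l$. The dimension of its homology is then its Euler characteristic, which is $c_l$. \QEDB

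\begin{theorem}\label{upper}
Let $(A,L)$ be general of type $(1,d)$ and let $r\geq 2$. Then $b_{p,2}\leq 2(m-1)(n/r)^3\beta(d,p)$.
\end{theorem}

\noindent\textit{Proof.} In the family $\cX$, a limit of Koszul cycles is a Koszul cycle. So Lemmas \ref{voisin} and \ref{fibre} (1) give $b_{m-1,1}\leq\frac dm h^0(\cF(n))$. By Lemmas \ref{euler} (1) and \ref{fibre} (2), this says that $b_{p,2}\leq\frac dmh^1(\cF(n))$. Since $\cF^\vee=\ext^{m-2}\cF(3m)$, Serre duality yields
$$h^1(\cF(n))=h^{m-2}(\ext^{m-2}\cF(j)).$$
If $m=2$, then $j\leq 0$ and this number is $\binom{4}{j}$, so we are done. Let $m\geq3$. The first sequence of \eqref{two} gives the resolution
$$0\to\ext^{m-2}\cF\to\ext^{m-2}\cF_1\to\ext^{m-3}\cF_1\otimes\CC^2\to\dots\to\cO\otimes\Sym^{m-2}\CC^2\to 0,$$
and the second one gives a filtration of each $\ext^k\cF_1$. Using Lemma \ref{bott} and $c_{l-2}\leq c_l$, we obtain
$$h^{m-2}(\ext^{m-2}\cF(j))\leq(m-1)\sum_{k=0}^{m-2}\sum_{i=0}^3\binom 3ih^k(\ext^{k-i}\cF_0(j-2i))\leq 16(m-1)c_j .$$
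If $j<0$, then $c_j=0$. If $j\geq0$, we have $\binom{2m}{j-i}\leq(j/n)^i\binom{2m}{j}$, because $2m-j=n$. Since $n-j=2r$, it follows that
$$c_j\leq\left(1-\frac{j^2}{n^2}\right)^{-3}\binom{2m}{j}\leq\left(\frac{n}{2r}\right)^3\binom{2m}{j}.$$
This gives the asserted inequality. \QEDB

\section{Smoothings of syzygies and lower bounds}

We now produce syzygies on the smooth fibres of $\cX$. We first count a distinguished space of syzygies of $X$. Next we write down generators of this space. Finally we lift the generators with the help of vector bundles. The lower bound is empty when $j<0$, so in this section we assume $j\geq 0$.

\subsection{Buchsbaum--Rim syzygies} The Buchsbaum--Rim complex of the surjection $\partial^\vee$ is exact (see \cite{E}, Section A2.6). It gives an equivariant resolution
$$0\to\cC_{m-2}\to\dots\to\cC_0\to\cF\to 0,\qquad\cC_k=\ext^{m+2+k}\cH^\vee\otimes\det\cA\otimes\Sym^k\cA,$$
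in which $\cC_0\to\cF\subset\cH^\vee$ is contraction with $\ext^{m+1}\partial$. Let $K^\circ\subset K_{m-1,1}(X,\cO_X(1))$ be the image of $H^0(S,\cC_0\otimes N)$.

\begin{proposition}\label{count}
We have $\dim K^\circ=\chi(d,m)+\beta(d,p)$. Moreover $K^\circ=0$ if $r\leq 3$.
\end{proposition}

\noindent\textit{Proof.} By Lemma \ref{fibre} we may work on $\PP$, where we must show that $H^0(\cC_0(n))\to H^0(\cF(n))$ has rank $\chi(\cF(n))+\binom{2m}j$. By \eqref{restrictions}, $\cC_k(n)$ is the sum of $\binom{2m}{m-2-k}$ copies of $\Sym^k\cA(r-4-2k)$. The case $k=0$ gives the last assertion. If $m=2$, then $r=2$ and $\cF(n)=\cO(-2)$, and the claim is clear. So let $m\geq 3$.

Put $\cA'=\cO(1)^{\oplus m}\oplus\cO$. The Euler sequence gives
$$0\to\Sym^{k-1}(\cA'\oplus\cO)\to\Sym^k(\cA'\oplus\cO)\to\Sym^k\cA\to0 .$$
Hence every twist of $\Sym^k\cA$ has $H^i=0$ for $0<i<m-2$, and it has the same $h^0$ and $\chi$ as the corresponding twist of $\Sym^k\cA'$. For $k\geq 2$ the image of $\cC_k(n)\to\cC_{k-1}(n)$ is resolved by at most $m-3$ such bundles, so its $H^1$ vanishes. Thus the complex $H^0(\cC_\bullet(n))$ is a resolution of the image of $H^0(\cC_0(n))$ in $H^0(\cF(n))$. Writing $l=m-2-k$, we find that the required rank is
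$$\sum_k(-1)^kh^0(\cC_k(n))=\chi(\cF(n))+\sum_{l=0}^{m-2}(-1)^l\binom{2m}{l}h^{m-1}(\Sym^k\cA'(r-4-2k)).$$
By Serre duality,
$$h^{m-1}(\Sym^k\cA'(r-4-2k))=\sum_{i=0}^k\dim\Sym^i\CC^m\cdot\dim\Sym^{j-2l-i}\CC^m=\dim\Sym^{j-2l}\CC^{2m}.$$
The last equality holds because $j\leq m-2$ implies $j-2l\leq k$. So the sum over $l$ is the coefficient of $x^j$ in $(1-x^2)^{2m}/(1-x)^{2m}=(1+x)^{2m}$. \QEDB

\subsection{Generators} Suppose now that $r\geq4$, so that $m\geq 4$. Put $h=m+2$ and $e=r-4$; then $d=2h+e$. For $Y\in E_h$, let $Y^-$ be its translate by $\tau$, and consider
$$Z=\{(Y,G)\in E_h\times E_e:\ Y+Y^-+G\in|L|\}.$$
This is the fibre over some point $z_0$ of the smooth map $\varpi:E_h\times E_e\to E$ given by $\varpi(Y,G)=2\sigma(Y)+\sigma(G)$. Let $Z^\circ\subset Z$ be the dense open set where $Y$ and $G$ are reduced and $G$ is disjoint from its translate by $\tau$.

Take $(Y,G)\in Z^\circ$ with $Y=x_1+\dots+x_h$, and let $s$ and $g$ be the canonical sections of $\cO(Y)$ and $\cO(G)$. Evaluation of functions at $x\in E$ is a rational section $\ev_x$ of $\cH^\vee$, with simple poles where $D$ contains $x$ or $x+\tau$. By \eqref{periods} we have $\cC_0\otimes N=\ext^h\cH^\vee\otimes L^{(m)}$. So we get a regular section
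$$\varepsilon_{Y,G}=(ss^-g)^{(m)}\,\ev_{x_1}\wedge\dots\wedge\ev_{x_h}\in H^0(S,\cC_0\otimes N).$$

\begin{lemma}\label{span}
The sections $\varepsilon_{Y,G}$ with $(Y,G)\in Z^\circ$ span $H^0(S,\cC_0\otimes N)$.
\end{lemma}

\noindent\textit{Proof.} Let $\cW=\sigma_*(\cC_0\otimes N)$. Write $\cP$ for the Poincar\'e bundle and $M_y=M\otimes\cP_y$, so that $\sigma^{-1}(y)=|M_y|$. On this fibre $\cC_0\otimes N$ is $\ext^hH^0(M_y\otimes M_y^+)^\vee\otimes\cO(e)$. Put $\cN=\det(M\otimes M^+)^{[h]}\boxtimes M^{(e)}$. Then
$$\cW_y^\vee\cong\ext^hH^0(M_y\otimes M_y^+)\otimes\Sym^eH^0(M_y)=H^0(E_h\times E_e,\cN\otimes\varpi^*\cP_y).$$
Since $2m>h$, the line bundles $\cN\otimes\varpi^*\cP_y$ are globally generated and have no higher cohomology. Let $\cS=\varpi_*\cN$. Then $H^1(\cS\otimes\cP_y)=0$ for all $y$, so the Fourier--Mukai transform $\widehat{\cS}$ is a vector bundle. By the seesaw principle, the identifications above hold in families up to a line bundle on $E$. Thus $\cW=\widehat{\cS}^\vee\otimes\cL$ for some $\cL\in\Pic(E)$.

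In terms of $t\in H^0(M_y)$, the restriction of $\varepsilon_{Y,G}$ to $|M_y|$ is a non-zero multiple of the determinant of evaluation on $Y$ times $\prod_{x\in G}t(x)$. In other words, $\varepsilon_{Y,G}:\widehat{\cS}\to\cL$ is at every $y$ a non-zero multiple of evaluation at the point $(Y,G)$. This point also gives an evaluation map $\cS\to\cO_{z_0}$, whose transform $\widehat{\cS}\to\widehat{\cO}_{z_0}$ is a surjection with the same kernel as $\varepsilon_{Y,G}$. Hence $\cL\cong\widehat{\cO}_{z_0}$ and the two maps are proportional. The Fourier--Mukai transform is an equivalence (see \cite{Mu1}), so
$$H^0(\cW)=\Hom(\widehat{\cS},\widehat{\cO}_{z_0})=\Hom(\cS,\cO_{z_0}).$$
The fibre of $\cS$ at $z_0$ injects into $H^0(Z,\cN|_Z)$, and $Z$ is reduced. Therefore the evaluations at points of $Z^\circ$ span $\Hom(\cS,\cO_{z_0})$. \QEDB

We recall the construction of \cite{V1} and \cite{AN}. Let $W$ be a vector space with basis $s,b_1,\dots,b_{m+1}$, and let $\langle\,,\rangle:\ext^2W\to V$ be linear. Put $f_k=\langle s,b_k\rangle$ and $f_{kl}=\langle b_k,b_l\rangle$, and define
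\begin{equation}\label{gamma}
\gamma=\sum_{k<l}(-1)^{k+l}f_{kl}\otimes f_1\wedge\dots\wedge\widehat{f_k}\wedge\dots\wedge\widehat{f_l}\wedge\dots\wedge f_{m+1}\in V\otimes\ext^{m-1}V .
\end{equation}
The coefficients of the Koszul differential of $\gamma$ are the Pl\"ucker quadrics $\pm(f_if_{kl}-f_kf_{il}+f_lf_{ik})$. So $\gamma$ is a cycle whenever $\langle\,,\rangle$ is the determinant map on sections of a rank two bundle.

\begin{lemma}\label{cramer}
Let $(Y,G)\in Z^\circ$. Extend $s$ to a basis of $W=H^0(\cO(Y))$ and put $\langle b,b'\rangle=g\,(b\,b'^{-}-b'b^-)$. Then the image of $\varepsilon_{Y,G}$ in $K^\circ$ is a non-zero multiple of the class of $\gamma$.
\end{lemma}

\noindent\textit{Proof.} We compare the two at a general divisor $D=y_1+\dots+y_m$. Let $\varphi_k=b_k/s$. Then $f_k=gss^-(\varphi_k^--\varphi_k)$ and $f_{kl}=\varphi_kf_l-\varphi_lf_k$. Write $\varphi$ and $f$ for the vectors $(\varphi_k)$ and $(f_k)$ of length $m+1$. By Laplace expansion, the components \eqref{components} of $\gamma$ are, up to a common sign,
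\begin{equation}\label{det}
\gamma_i=\det\big(\varphi(y_i),f(y_1),\dots,f(y_m)\big).
\end{equation}

On the other hand, the functionals $\rho_k(w)=\sum_l\Res_{x_l}(\varphi_kw\,dz)$ form a basis of the combinations of the $\ev_{x_l}$ that kill the constants. So contracting $\ev_{x_1}\wedge\dots\wedge\ev_{x_h}$ with $\partial z=\tau$ gives $\rho_1\wedge\dots\wedge\rho_{m+1}$, up to a non-zero factor independent of $D$. By the residue theorem,
$$\rho_k\big(\partial\zeta(z-y_i)\big)=\varphi_k(y_i)-\varphi_k^-(y_i),$$
and the restriction of $\rho_k$ to $H^0(\cO(D))$ is the element $-(\varphi_k(y_1),\dots,\varphi_k(y_m))$ of $\cT$. The periods of $z$ and $\zeta(z-y_1)$ do not depend on $D$. So under \eqref{periods}, $z\wedge\zeta(z-y_1)\wedge\dots\wedge\zeta(z-y_m)$ is dual, up to a constant, to the wedge product of the idempotents of $\cO_D$. Contracting with the $\partial\zeta(z-y_i)$ and multiplying by $\prod_i(ss^-g)(y_i)$, we therefore obtain \eqref{det} up to a non-zero constant. \QEDB

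\subsection{Smoothings of the generators} Let $\widehat{\cX}$ be the base change of $\cX$ to the completion $\CC[[t]]$ of $T$ at $0$. By Nakayama's lemma, $H^0(\cO_{\widehat{\cX}}(1))=V\otimes\CC[[t]]$. We call a class in $K_{m-1,1}(X,\cO_X(1))$ \emph{liftable} if it is represented by the reduction of a Koszul cycle on $\widehat{\cX}$. The liftable classes form a linear subspace, whose dimension is at most the number $b_{m-1,1}$ of a general abelian surface.

\begin{lemma}\label{lift}
Let $\cE$ be a simple rank two bundle on $X$ with $\det\cE=\cO_X(1)$ and $H^1(\cE)=0$. Then the classes \eqref{gamma} formed from sections of $\cE$ are liftable.
\end{lemma}

\noindent\textit{Proof.} As in \cite{Mu2}, the obstructions to extending $\cE$ with determinant $\cO(1)$ over the infinitesimal neighbourhoods of $X$ lie in $H^2$ of the sheaf of trace free endomorphisms. This group vanishes by Serre duality, since $\omega_X$ is trivial and $\cE$ is simple. By Grothendieck's existence theorem, $\cE$ extends to a bundle on $\widehat{\cX}$ with determinant $\cO(1)$. All its sections extend because $H^1(\cE)=0$. Now apply \eqref{gamma} to the extended sections. \QEDB

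When $G\neq 0$, the linear forms in Lemma \ref{cramer} have base points on the double curve of $X$. We remove them by a perturbation.

\begin{proposition}\label{liftable}
Every class in $K^\circ$ is liftable.
\end{proposition}

\noindent\textit{Proof.} By Lemmas \ref{span} and \ref{cramer} it suffices to treat the class attached to a point $(Y,G)\in Z^\circ$. Let $B=\cO(Y+G)$, which has degree $d-h$. Let $Q$ be the divisor of $g^-$, that is, the translate of $G$ by $\tau$. Then $L=B\otimes B^-(-Q)$. For each $x\in G$ choose a linear map $\kappa_x:B_{x+\tau}\to B_x$ between fibres, and put
$$W_\kappa=\{b\in H^0(B):\ b(x)=\kappa_xb(x+\tau)\text{ for all }x\in G\},\qquad\langle b,b'\rangle=\frac{b\,b'^{-}-b'b^-}{g^-}\in V .$$
For $\kappa=0$ these $e$ conditions are independent, $W_0=g\cdot H^0(\cO(Y))$, and we recover the pairing of Lemma \ref{cramer}. So for small $\kappa$ the spaces $W_\kappa$ have dimension $h$, and they have bases converging to the given basis of $W_0$. A linear subspace is closed. Hence it is enough to prove the following: if $\kappa$ is small and every $\kappa_x$ is non-zero, then $\langle\,,\rangle$ is the determinant map on the sections of a bundle $\cE$ as in Lemma \ref{lift}.

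\smallskip
\emph{The bundle on $\widetilde X$.} Extend each $\kappa_x$ to an isomorphism $B^+\to B$ near $x$, or equivalently $B\to B^-$ near $x+\tau$. Let $\widetilde{\cE}$ be the sheaf of pairs $(a,a')$ of the following kind. The entry $a$ is a section of $\pi^*B$. The entry $a'$ is a meromorphic section of $\cO(1)\otimes\pi^*B^{-1}$, regular outside $\pi^{-1}(G\cup Q)$, such that for every $x\in G$
$$a'-\frac{\kappa_xa}{g^-}\,u\ \text{ is regular along }\pi^{-1}(x+\tau),\qquad a'+\frac{\kappa_x^{-1}a}{g}\,v\ \text{ is regular along }\pi^{-1}(x).$$
This is a vector bundle, and it sits in an exact sequence
\begin{equation}\label{extension}
0\to\cO(1)\otimes\pi^*B^{-1}\to\widetilde{\cE}\to\pi^*B\to 0 .
\end{equation}

\emph{The gluing.} Write a value of a section on $\Sigma_0$ over $z$ as $(a_0,c_0u)$, and a value on $\Sigma_\infty$ over $z-\tau$ as $(a_\infty,c_\infty v)$. We identify them by
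\begin{equation}\label{glue}
a_\infty=g^-c_0,\qquad c_\infty=-a_0/g^- .
\end{equation}
For $z\notin Q$ these are regular coordinates on both sides, and \eqref{glue} is an isomorphism. Near $z=x+\tau\in Q$ the regular coordinates are $a_0$ and $\bar c_0=c_0-\kappa_xa_0/g^-$ on $\Sigma_0$, and $a_\infty$ and $\bar c_\infty=c_\infty+\kappa_x^{-1}a_\infty/g^-$ on $\Sigma_\infty$. In these coordinates \eqref{glue} reads
$$a_\infty=\kappa_xa_0+g^-\bar c_0,\qquad\bar c_\infty=\kappa_x^{-1}\bar c_0,$$
which is again an isomorphism. So $\widetilde{\cE}$ descends to a bundle $\cE$ on $X$. Since \eqref{glue} has determinant $1$, we have $\det\cE=\cO_X(1)$.

\smallskip
\emph{Cohomology.} The first entry of a global section of $\cE$ is some $b\in H^0(B)$. By \eqref{glue} the section must then be
$$\left(b,\ \frac{b^-}{g^-}\,u-\frac{b^+}{g}\,v\right).$$
This pair lies in $\widetilde{\cE}$ exactly when $b\in W_\kappa$. Thus $H^0(\cE)=W_\kappa$. The determinant of the sections given by $b$ and $b'$ is $fu+f^+v$ with $f=\langle b,b'\rangle$, as required. By \eqref{extension} we have $H^0(\widetilde{\cE}^\vee)=0$, so $H^2(\cE)=0$ by duality. Moreover
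$$\chi(\cE)=\chi(\widetilde{\cE})-\chi(\cE|_E)=2h+(d-h)-d=h .$$
Since $h^0(\cE)=h$, we conclude that $H^1(\cE)=0$.

\smallskip
\emph{Simplicity.} On a fibre of $\pi$ the bundle $\widetilde{\cE}$ is $\cO(1)\oplus\cO$, so an endomorphism of $\cE$ preserves the subbundle in \eqref{extension}. After subtracting a scalar, we may assume that it maps $\widetilde{\cE}$ into this subbundle. At a general point of $E$, its image then lies in both lines $\{a_0=0\}$ and $\{a_\infty=0\}$. These lines are distinct by \eqref{glue}. So on a general fibre of $\pi$ we have a map $\cO(1)\oplus\cO\to\cO(1)$ vanishing at two points, and such a map is zero. \QEDB

\begin{theorem}\label{lower}
Let $L$ be a base point free line bundle of type $(1,d)$ on an abelian surface $A$, and let $d\geq 2p+6$. Then $b_{p,2}\geq\beta(d,p)$.
\end{theorem}

\noindent\textit{Proof.} We may assume $j\geq0$. For a general surface we have $b_{m-1,1}\geq\dim K^\circ$. Indeed, this follows from Proposition \ref{liftable} if $r\geq 4$, and $K^\circ=0$ otherwise. The spaces $H^0(L)$ and $H^0(L^2)$ have constant dimension in families, so $b_{m-1,1}$ is upper semicontinuous and the inequality holds for every $(A,L)$. By Proposition \ref{count} and Lemma \ref{euler} (1),
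$$b_{p,2}=b_{m-1,1}-\chi(d,m)\geq\beta(d,p).$$
Together with Theorem \ref{upper}, this also completes the proof of Theorem \ref{A}. \QEDB

\begin{remark}
The first case in which Theorem \ref{lower} goes beyond the Hilbert function is $d=12$, $p=2$. There $\chi(12,4)=81$ and $\dim K^\circ=84$. The variety $Z$ consists of four copies of $\PP^5$, which give four rank two bundles with six sections each.
\end{remark}

\section{Betti numbers of general twists}

In this last section we replace the trivial bundle by a general $\alpha\in\Pic^0(A)$. On the scroll, such a bundle comes with a gluing parameter. Letting this parameter tend to zero gives a much simpler picture than the one in the previous sections.

\begin{theorem}\label{twisted}
Let $(A,L)$ be general of type $(1,d)$, let $\alpha\in\Pic^0(A)$ be general, and let $a\geq0$. Then the bundle $\ext^aM_L\otimes L\otimes\alpha$ has $h^0=\max(\delta_a,0)$, $h^1=\max(-\delta_a,0)$ and $h^2=0$. Consequently Theorem \ref{B} holds.
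\end{theorem}

\noindent\textit{Proof.} Let $\xi$ be the kernel of the surjection $V\otimes\cO_E\to L\oplus L^+$. It has rank $d-2$ and degree $-2d$, and its fibre at $z$ is $H^0(L(-z-(z+\tau)))$. So, up to a twist by a line bundle, $\xi$ is the pullback under $z\mapsto-2z$ of the Fourier--Mukai transform of a line bundle of degree $d-2$. In particular it is semistable. Hence for $\eta\in\Pic^0(E)$ the bundle $\ext^a\xi\otimes L^+\otimes\eta$ is semistable, and its degree is $\delta_a$. For general $\eta$ it has at most one non-zero cohomology group. Fix such an $\eta$.

Choose an isomorphism $\eta\cong\eta^-$. For $c\in\CC^*$, gluing $\pi^*\eta$ by $c$ times this isomorphism gives a line bundle $\alpha_c$ on $X$. Let $M_X=\ker(V\otimes\cO_X\to\cO_X(1))$ and $\cG=\nu^*(\ext^aM_X(1))\otimes\pi^*\eta$. Then
$$\ext^aM_X(1)\otimes\alpha_c=\ker\big(\rho_0-c\rho_\infty:\nu_*\cG\to\cG|_{\Sigma_0}\big),$$
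where $\rho_0$ and $\rho_\infty$ are induced by restriction to $\Sigma_0$ and $\Sigma_\infty$. This map is surjective for every $c\in\CC$, so the kernels form a flat family. The member at $c=0$ is $\nu_*(\cG(-\Sigma_0))$. We have $\cO(1)(-\Sigma_0)=\pi^*L^+$ and an exact sequence
$$0\to\pi^*\xi\to\nu^*M_X\to\cO(-1)\otimes\pi^*(L\otimes L^+)\to0 .$$
Since $\cO(-1)$ has no cohomology on the fibres of $\pi$, we get $H^i(\cG(-\Sigma_0))=H^i(E,\ext^a\xi\otimes L^+\otimes\eta)$. By semicontinuity, $\ext^aM_X(1)\otimes\alpha_c$ has the asserted cohomology for general $c$.

The bundle $\alpha_c$ is topologically trivial, so it is the exponential of a class in $H^1(\cO_X)$. The number $h^1(\cO)$ is constant in the family $\cX$. So this class extends over a small disc in $T$, and $\alpha_c$ deforms to topologically trivial line bundles on the nearby fibres. By semicontinuity, the assertion holds for some triple $(A,L,\alpha)$ with $A$ smooth. It is an open condition on an irreducible family of triples, so it holds for a general one. Theorem \ref{B} now follows from Lemma \ref{euler} (2). \QEDB

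\begin{thebibliography}{AFPRW}

\bibitem[AFPRW]{AFPRW} M. Aprodu, G. Farkas, \c{S}. Papadima, C. Raicu, J. Weyman, \emph{Koszul modules and Green's conjecture}, Invent. Math. \textbf{218} (2019).

\bibitem[AN]{AN} M. Aprodu, J. Nagel, \emph{Non-vanishing for Koszul cohomology of curves}, Comment. Math. Helv. \textbf{82} (2007).

\bibitem[BH]{BH} H.-C. Graf v. Bothmer, K. Hulek, \emph{Geometric syzygies of elliptic normal curves and their secant varieties}, Manuscripta Math. \textbf{113} (2004).

\bibitem[DHS]{DHS} O. Debarre, K. Hulek, J. Spandaw, \emph{Very ample linear systems on abelian varieties}, Math. Ann. \textbf{300} (1994).

\bibitem[EL]{EL} L. Ein, R. Lazarsfeld, \emph{The gonality conjecture on syzygies of algebraic curves of large degree}, Publ. Math. IH\'ES \textbf{122} (2015).

\bibitem[E]{E} D. Eisenbud, \emph{Commutative algebra with a view toward algebraic geometry}, Graduate Texts in Mathematics 150, Springer, 1995.

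\bibitem[GP]{GP} M. Gross, S. Popescu, \emph{Equations of $(1,d)$-polarized abelian surfaces}, Math. Ann. \textbf{310} (1998).

\bibitem[I]{I} A. Ito, \emph{Higher syzygies on general polarized abelian varieties of type $(1,\dots,1,d)$}, arXiv:2011.09687.

\bibitem[KL]{KL} A. K\"uronya, V. Lozovanu, \emph{A Reider-type theorem for higher syzygies on abelian surfaces}, arXiv:1509.08621.

\bibitem[Ma]{Ma} N. Manolache, \emph{Syzygies of abelian surfaces embedded in $\PP^4(\CC)$}, J. Reine Angew. Math. \textbf{384} (1988).

\bibitem[MS]{MS} N. Manolache, F.-O. Schreyer, \emph{Moduli of $(1,7)$-polarized abelian surfaces via syzygies}, arXiv:math/9812121.

\bibitem[Mu1]{Mu1} S. Mukai, \emph{Duality between $D(X)$ and $D(\hat X)$ with its application to Picard sheaves}, Nagoya Math. J. \textbf{81} (1981).

\bibitem[Mu2]{Mu2} S. Mukai, \emph{Symplectic structure of the moduli space of sheaves on an abelian or K3 surface}, Invent. Math. \textbf{77} (1984).

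\bibitem[P]{P} J. Park, \emph{Syzygies of tangent developable surfaces and K3 carpets via secant varieties}, arXiv:2212.07584.

\bibitem[RS]{RS} C. Raicu, S. Sam, \emph{Bi-graded Koszul modules, K3 carpets, and Green's conjecture}, Compos. Math. \textbf{158} (2022).

\bibitem[R]{R} A. Rojas, \emph{The basepoint-freeness threshold of a very general abelian surface}, arXiv:2107.01896.

\bibitem[V1]{V1} C. Voisin, \emph{D\'eformation des syzygies et th\'eorie de Brill--Noether}, Proc. London Math. Soc. \textbf{67} (1993).

\bibitem[V2]{V2} C. Voisin, \emph{Green's generic syzygy conjecture for curves of even genus lying on a K3 surface}, J. Eur. Math. Soc. \textbf{4} (2002).

\bibitem[W]{W} J. Weyman, \emph{Cohomology of vector bundles and syzygies}, Cambridge Tracts in Mathematics 149, Cambridge University Press, 2003.

\end{thebibliography}

\end{document}
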